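\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EQ}{\mathbb E_{\mathbb Q}}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\UU}{\mathcal U}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Systems of conservation laws with Brownian fluxes]{Symmetric systems of conservation laws and the Euler equations with multiple Brownian fluxes}
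\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a suitable conservative Stratonovich perturbation of the flux, of arbitrarily small intensity, makes symmetric systems of conservation laws globally well posed in every dimension. The same holds for the incompressible Euler and Navier--Stokes equations, in particular in three dimensions, with a quadratic, translation invariant noise that preserves the energy of smooth solutions. Every square integrable datum has a global weak solution. It is pathwise unique without any entropy or energy condition, although singularities do form in the inviscid case. The flux is written as a superposition of scalar fluxes, each acting on one component of the unknown and driven by its own Brownian motion, and the resulting equation is monotone in $H^{-1}$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the system of stochastic conservation laws
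\begin{equation}\label{eq:sys}
\begin{cases}
du+\sum_{j}\partial_jF^j(u)\,dt+\ve\sum_{m,j}\partial_jA_m(u)\circ dW^{m,j}=0 &\text{in }\T^N\times(0,\infty),\\[1mm]
u=u_0&\text{on }\T^N\times\{0\},
\end{cases}
\end{equation}
where $u$ takes values in $\R^n$, $\ve>0$, and the $W^{m,j}$ are independent Brownian motions. The system is symmetric, that is, $F^j=\nabla\Phi^j$. The $A_m$ are gradients as well, so that $|u|^2$ is an entropy for every term. The simplest instance is
\[
du+\tfrac12\partial_xu^2\,dt+\tfrac\ve2\,\partial_xu^2\circ dW=0 .
\]
We treat at the same time the incompressible Euler ($\nu=0$) and Navier--Stokes ($\nu>0$) equations
\begin{equation}\label{eq:euler}
du+\big(P\dv(u\otimes u)-\nu\Delta u\big)dt+\ve\sum_iB_i(u,u)\circ dW^i=0,\qquad \dv u=0 .
\end{equation}
Here $P$ is the Leray projection. The $B_i$ are translation invariant bilinear operators with divergence free values which, like the Euler nonlinearity, satisfy
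\begin{equation}\label{eq:Bi}
\la B_i(u,u),u\ra=0\quad\text{for smooth }u,\qquad\qquad\sum_i\|B_i(u,u)\|_{H^{-1}}^2\le C\|u\|_{L^4}^4 .
\end{equation}

For $\ve=0$ there is no general theory of weak solutions of \eqref{eq:sys} when $n,N\ge2$. The Keyfitz--Kranzer systems $F^j=f_j(|u|)u$ are symmetric, and Bressan \cite{B03} found ill-posed Cauchy problems among them. For the Euler equations, De Lellis and Sz\'ekelyhidi \cite{DS10} showed that bounded weak solutions are not unique even under energy inequalities.

For $n=1$, equations like \eqref{eq:sys} have pathwise entropy solutions. These were introduced by Lions, Perthame and Souganidis \cite{LPS13,LPS14}, and Gess and Souganidis \cite{GS15} extended them to inhomogeneous fluxes with multiple rough signals. The theory rests on the kinetic formulation and the $L^1$-contraction, and neither is available for systems. Later work showed that noise in the flux improves regularity \cite{GS17,CG19}, always within a class of solutions defined by a condition on the entropy production.

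Whether noise can by itself restore well-posedness for the equations of fluid dynamics is the guiding question of Flandoli's lectures \cite{F11}. Transport noise does so for linear transport equations \cite{FGP10}, but not for Burgers' equation, where a translation removes it. For the three-dimensional Euler equations, non-uniqueness survives both stochastic forcing \cite{HZZ22} and transport noise \cite{HLP24}. On the positive side, a rough transport noise gives uniqueness for the two-dimensional Euler equations with unbounded vorticity \cite{CM23}, and a strong transport noise controls the three-dimensional Navier--Stokes vorticity with high probability \cite{FL21}. Blow-up can also be prevented by a noise whose size grows with a strong norm of the solution \cite{BMX23}, at the price of energy conservation. To our knowledge, no energy preserving noise was known to give global existence and uniqueness for \eqref{eq:euler} with $N=3$, or for multidimensional systems.

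We construct such noises. \emph{For every $\ve>0$ and every datum in $L^2$, \eqref{eq:sys} and \eqref{eq:euler} have a global weak solution, and this solution is pathwise unique} (Theorem~\ref{thm:main}). For \eqref{eq:sys} with polynomial fluxes, finitely many polynomial $A_m$ suffice, and they depend only on $n$ and the degree. For \eqref{eq:euler}, the datum is divergence free with mean zero, and uniqueness holds among all adapted weak solutions in $L^4_{t,x}$.

The noise does not act on smooth solutions as a viscosity. For \eqref{eq:euler} with $\nu=0$, smooth data stay smooth and keep their energy for a positive time. Almost surely they later become singular and lose all of it (Theorem~\ref{thm:energy}), and uniqueness persists through the singularities. We also prove the inviscid limit, and convergence to the smooth deterministic solution as $\ve\to0$ (Theorem~\ref{thm:limits}). For scalar laws, every weak solution turns out to be the pathwise entropy solution. For polynomial systems, the solution is a limit of compositions of scalar pathwise entropy solutions (Theorem~\ref{thm:split}).

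The proof has three ingredients. First, if a scalar flux $g$ is driven by an isotropic Brownian motion, then the It\^o correction is $\frac12\Delta\beta(u)$ with $\beta'=(g')^2$. By the Cauchy--Schwarz inequality it dominates the noise in $H^{-1}$. This monotonicity, unlike the $L^1$-contraction, survives when different fluxes act on different components of a vector. Second, symmetric fluxes are superpositions of such scalar fluxes, so Girsanov's theorem removes the deterministic nonlinearity. Third, for incompressible fluids the component $e\cdot u$ cannot be evolved alone without violating the constraint. We replace it by a family of Fourier multipliers with random phases. Each of them is compatible with the constraint, and on average they reproduce every triad interaction of $e\cdot u$.

Several of these ideas have antecedents. The monotonicity method is that of Krylov and Rozovskii \cite{KR81}. A balance between a nonlinear gradient noise and its It\^o correction is used for stochastic curve shortening in \cite{ER12,GR17}, and the $H^{-1}$-norm is central in \cite{CM23}. Removing a conservative nonlinearity by Girsanov's theorem is due to Barbato, Flandoli and Morandin \cite{BFM10} for the dyadic model; see \cite{BBF14} for a regularized Euler equation. In those works the noise is linear and the uniqueness is in law. Triad couplings that are white in time appear in the turbulence model of \cite{FLB74}. Averages of the Euler nonlinearity over multipliers appear, for another purpose, in \cite{T16}, and random splittings into conservative pieces in \cite{AMM23}.

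The results have definite limits. The entropy must be quadratic in the conserved variables, which excludes compressible gas dynamics, and the fluxes do not depend on $x$. The noise is designed rather than derived from physics, and for \eqref{eq:euler} it is nonlocal and infinite dimensional. The stability constants blow up as $\ve\to0$, so nothing follows about uniqueness or regularity for $\ve=0$.

\subsection*{Organization of the paper}
Section~\ref{sec:setting} contains the assumptions, the construction of the noises and the main theorem. Uniqueness is proved in Section~\ref{sec:unique} and existence in Section~\ref{sec:exist}. Section~\ref{sec:energy} deals with regularity and energy, Section~\ref{sec:limits} with the limits $\nu\to0$ and $\ve\to0$, and Section~\ref{sec:pathwise} with pathwise entropy solutions. The Appendix states the results that we quote.

\subsection*{Notation and terminology}
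The torus $\T^N=\R^N/(2\pi\Z)^N$ carries the normalized Lebesgue measure. We write $\la\cdot,\cdot\ra$ for the $L^2$-pairing, $\|\cdot\|_r$ for the $L^r$-norm and $\hat u(k)$ for the Fourier coefficients. We set $\Lambda=(-\Delta)^{1/2}$, with negative powers vanishing on constants, and $(u,v)_{-1}=\la\Lambda^{-1}u,\Lambda^{-1}v\ra$, with norm $\|\cdot\|_{-1}$. The projection onto the frequencies $|k|_\infty\le K$ is $\Pi_K$. By M.~Riesz's theorem, the $\Pi_K$ are uniformly bounded and converge strongly to the identity on $L^r$ for $1<r<\infty$. Filtrations satisfy the usual conditions.

\section{The noise and the weak solutions}\label{sec:setting}

\subsection*{Assumptions}
For $k\in\Z^N\setminus\{0\}$ let $P(k)=P(-k)\neq0$ be an orthogonal projection of $\R^n$, and set
\[
\HH=\{u\in L^2(\T^N;\R^n):\ \hat u(0)=0,\ P(k)\hat u(k)=\hat u(k)\text{ for }k\ne0\}.
\]
Let $P$ be the orthogonal projection onto $\HH$. We fix an integer $p\ge2$, put $V=\HH\cap L^{2p}$, and let $H$ be the completion of $\HH$ under $\|\cdot\|_{-1}$. The fluxes are $F^j=\nabla\Phi^j$, with $\Phi^j\in C^2(\R^n)$ and $|F^j(u)|\le C(1+|u|)^p$.

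A \emph{component} is an operator $L$ from $\HH$ to real functions of mean zero, of the form
\[
\widehat{Lu}(k)=\overline{\ell(k)}\cdot\hat u(k),\qquad \ell(k)\in P(k)\mathbb C^n,\quad|\ell(k)|=1,\quad\ell(-k)=\overline{\ell(k)} .
\]
Its adjoint multiplies $\hat f(k)$ by $\ell(k)$. Hence $L$ is a contraction in every $L^2$-based Sobolev norm, it commutes with translations, and
\begin{equation}\label{eq:coiso}
LL^*f=f\quad\text{for all $f$ of mean zero.}
\end{equation}
If $P(k)=I$, then $u\mapsto e\cdot u$ is a component for every unit vector $e$.

A \emph{noise} consists of a finite measure space $(\Theta,\pi)$ with $L^2(\pi)$ separable, and measurable families of components $L_\theta$ and scalar fluxes $g_\theta\in C^1(\R)$ with $g_\theta(0)=0$. Given $\ve>0$, $\nu\ge0$ and a cylindrical Wiener process $W$ on $\UU=L^2(\pi;\R^N)$, we consider
\begin{equation}\label{eq:main}
du+P\sum_j\partial_jF^j(u)\,dt+\ve\int_\Theta L_\theta^*\nabla g_\theta(L_\theta u)\circ W(d\theta,dt)=\nu\Delta u\,dt .
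\end{equation}
If $\pi$ is the counting measure on a finite set, $L_mu=e_m\cdot u$ and $\nu=0$, this is \eqref{eq:sys} with $A_m(u)=g_m(e_m\cdot u)e_m$.

Define $\beta_\theta(r)=\int_0^r(g_\theta')^2$. If $I$ is the interval with endpoints $r,r'$ and $\bar a$ is the mean of $g'_\theta$ on $I$, then
\begin{equation}\label{eq:D}
D_\theta(r,r'):=(r-r')(\beta_\theta(r)-\beta_\theta(r'))-(g_\theta(r)-g_\theta(r'))^2=|I|\int_I(g_\theta'-\bar a)^2\ge0 .
\end{equation}
For $u,v\in V$ and a trigonometric polynomial $\phi\in\HH$ we put
\[
\DD(u,v)=\int_\Theta\int_{\T^N}D_\theta(L_\theta u,L_\theta v)\,dx\,d\pi,\qquad
\sigma(u,\phi)(\theta)=\la g_\theta(L_\theta u),\nabla L_\theta\phi\ra\in\R^N .
\]
We assume that there are $c,C>0$ and $b\in\UU$ such that, for all such $u,v,\phi$,
\begin{gather}
|g_\theta'(r)|\le C(1+|r|)^{p-1},\tag{A1}\\
\int_\Theta\|L_\theta u\|_{2p}^{2p}\,d\pi\le C\|u\|_{2p}^{2p},\tag{A2}\\
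\DD(u,v)\ge c\big(\|u-v\|_4^4+\|u-v\|_{2p}^{2p}\big),\tag{A3}\\
\sum_j\la F^j(u),\partial_j\phi\ra=(\sigma(u,\phi),b)_\UU .\tag{A4}
\end{gather}
Condition (A3) says that the noise is genuinely nonlinear; note that $D_\theta=0$ for a linear flux. Condition (A4) says that the deterministic flux is a superposition of the noise fluxes.

We verify (A3) with the following remark. A monic polynomial of degree $q-1$ has mean square at least $c_q|I|^{2q-2}$ on any interval $I$. Hence, by \eqref{eq:D},
\begin{equation}\label{eq:monomial}
g(r)=r^q/q,\quad q\ge2\qquad\Longrightarrow\qquad D(r,r')\ge c_q|r-r'|^{2q}.
\end{equation}

The $m$-th powers of linear forms span the homogeneous polynomials of degree $m$. We may therefore fix a finite set $E$ of unit vectors of $\R^n$ such that the functions $(e\cdot u)^m$, $e\in E$, span this space for each $m\le p+1$. In particular, $E$ spans $\R^n$.

\subsection*{Symmetric systems}

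\begin{prop}\label{prop:sys}
Let $P(k)=I$ and $\gamma>n/2+2$.

\noindent{\rm(i)} There is a noise with finite $\Theta$, depending only on $n$ and $p$, for which {\rm(A1)--(A4)} hold whenever the $\Phi^j$ are polynomials of degree at most $p+1$.

\noindent{\rm(ii)} There is a noise, depending only on $n,p,\gamma$, for which they hold whenever each $\Phi^j$ is the sum of such a polynomial and a function in $H^\gamma(\R^n)$.

In both cases $L_\theta u=e_\theta\cdot u$ with unit vectors $e_\theta$.
\end{prop}

\begin{proof}
(i) Take $\Theta=E\times\{1,\dots,p\}$ with the counting measure. For $\theta=(e,q)$ let $L_\theta u=e\cdot u$ and $g_\theta(r)=r^q/q$. Then (A1) and (A2) are clear, and (A3) follows from \eqref{eq:monomial} with $q=2$ and $q=p$. By the choice of $E$, there are numbers $b^j(e,q)$ such that
\[
F^j(u)-F^j(0)=\sum_{e,q}b^j(e,q)\,g_{(e,q)}(e\cdot u)\,e .
\]
This gives (A4).

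(ii) Add to $\Theta$ two copies of $\R^n\setminus\{0\}$, each with the finite measure $(1+|\xi|)^{4-2\gamma}d\xi$. On both put $e_\xi=\xi/|\xi|$. Let $g_\xi(r)$ be $-\sin(|\xi|r)/|\xi|$ on the first copy and $(\cos(|\xi|r)-1)/|\xi|$ on the second. Then (A1)--(A3) persist. A function $\Psi\in H^\gamma(\R^n)$ can be written as
\[
\Psi(u)=\int\big(\alpha_1(\xi)\cos\xi\cdot u+\alpha_2(\xi)\sin\xi\cdot u\big)d\xi,\qquad\int(1+|\xi|)^{2\gamma}|\alpha_i|^2d\xi<\infty .
\]
Differentiating gives $\nabla\Psi(u)-\nabla\Psi(0)=\int b\,g_\xi(e_\xi\cdot u)e_\xi\,d\pi$, where $b=|\xi|^2(1+|\xi|)^{2\gamma-4}\alpha_i$ on the $i$-th copy. This $b$ belongs to $L^2(\pi)$.
\end{proof}

The restriction to mean zero is harmless here. If $u_0$ has mean $\bar u$, we pass to $u-\bar u$. This replaces $F^j$ by $F^j(\cdot+\bar u)$ and $g_\theta$ by $g_\theta(\cdot+e_\theta\cdot\bar u)-g_\theta(e_\theta\cdot\bar u)$, and it preserves (A1)--(A4).

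\subsection*{Incompressible fluids}
Let $n=N\ge2$, let $P(k)$ be the projection onto $k^\perp$, and let $\Phi^j(u)=\frac12|u|^2u_j$. Then
\[
P\sum_j\partial_jF^j(u)=P\big(\dv(u\otimes u)+\tfrac12\nabla|u|^2\big)=P\dv(u\otimes u).
\]
Incompressible magnetohydrodynamics has the same form, with unknown $(u,h)$, the Leray projection on both fields, and $\Phi^j=\frac12u_j(|u|^2+|h|^2)-h_j\,u\cdot h$. Both are covered by the next result.

\begin{prop}\label{prop:euler}
Let $p=2$ and let the projections $P(k)$ be arbitrary. There is a noise with $g_\theta(r)=r^2/2$, depending only on $P$, for which {\rm(A1)--(A4)} hold whenever the $\Phi^j$ are homogeneous cubic polynomials.
\end{prop}

\begin{proof}
Let $\Z^N_+$ contain exactly one element of each pair $\pm k\ne0$. Let $\zeta=(\zeta_k)_{k\in\Z^N_+}$ be independent and uniformly distributed on the unit circle, and write $\mathsf E$ for the expectation in $\zeta$. We take $\theta=(e,\zeta)$ with $e\in E$, and let $\pi$ be the product of the counting measure and the law of $\zeta$.

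For $k\in\Z^N_+$ write $P(k)e=a\omega$, where $a\in[0,1]$ and $\omega$ is a unit vector in $P(k)\R^n$. Define
\[
\ell_\theta(k)=z\,\omega,\qquad\ell_\theta(-k)=\bar z\,\omega,\qquad z=\frac{a+\zeta_k}{1+a\zeta_k},
\]
with $z=1$ if $a=1$. Since $|z|=1$, this defines a component $L_\theta$. The mean value property of holomorphic functions gives $\mathsf Ez=a$ and $\mathsf Ez^2=a^2$. Thus, for all $k\neq0$,
\begin{equation}\label{eq:moments}
\mathsf E\,\ell_\theta(k)=P(k)e,\qquad\mathsf E\,\ell_\theta(k)\otimes\ell_\theta(k)=P(k)e\otimes P(k)e .
\end{equation}
In particular $\mathsf EL_\theta u=e\cdot u$ for $u\in\HH$. Jensen's inequality gives $\mathsf E\|L_\theta w\|_4^4\ge\|e\cdot w\|_4^4$, and (A3) follows from \eqref{eq:monomial}.

Let $u\in\HH$ be a trigonometric polynomial and fix $x$. Then $L_\theta u(x)-e\cdot u(x)$ is a sum over $k\in\Z^N_+$ of independent centered real variables, bounded by $4|\hat u(k)|$. Its fourth moment is therefore at most $C\|u\|_2^4$. This proves (A2) for trigonometric polynomials, and then on $V$ by density.

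It remains to check (A4). Let $u,\psi\in\HH$ be trigonometric polynomials. The integral of $(L_\theta u)^2L_\theta\psi$ is a sum over nonzero frequencies with $k_1+k_2+k_3=0$. No two of these are opposite, since the third would then vanish, and they are not all equal. So either the three symbols $\ell_\theta(k_i)$ are independent, or two frequencies coincide and the third symbol is independent of theirs. In both cases \eqref{eq:moments} lets us replace each symbol by its mean. Hence
\begin{equation}\label{eq:triad}
\mathsf E\,\la(L_\theta u)^2,L_\theta\psi\ra=\la(e\cdot u)^2,e\cdot\psi\ra .
\end{equation}
This extends to $u\in\HH$, because $L_\theta\psi$ is bounded uniformly in $\theta$. Now write $\Phi^j(u)=\frac16\sum_eb^j(e)(e\cdot u)^3$, so that $F^j(u)=\frac12\sum_eb^j(e)(e\cdot u)^2e$. Then \eqref{eq:triad} with $\psi=\partial_j\phi$ gives (A4) with $b(\theta)=b(e)$.
\end{proof}

If $(h_i)$ is an orthonormal basis of $\UU$, this noise has the form in \eqref{eq:euler}, with
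\[
B_i(u,v)=\tfrac12\int_\Theta L_\theta^*\,h_i(\theta)\cdot\nabla(L_\theta u\,L_\theta v)\,d\pi .
\]
The first property in \eqref{eq:Bi} holds because $\la\nabla\vt^2,\vt\ra=0$. The second follows from Parseval's identity and (A2).

\subsection*{Weak solutions}
The noise in \eqref{eq:main} is made of the vector fields $X(u)=L^*\partial_jg(Lu)$. For smooth $u$ they satisfy $\la X(u),u\ra=0$ and, by \eqref{eq:coiso},
\[
DX(u)X(u)=L^*\partial_j\big(g'(Lu)\,\partial_jg(Lu)\big)=L^*\partial_j^2\beta(Lu).
\]
The It\^o correction of \eqref{eq:main} is therefore $\frac{\ve^2}2\int L_\theta^*\Delta\beta_\theta(L_\theta u)\,d\pi$. It is in divergence form, and we use it, as is customary, to give meaning to the Stratonovich equation.

\begin{defn}\label{def:weak}
Let $u_0\in H$. A weak solution of \eqref{eq:main} is an adapted process $u$ with paths in $C([0,\infty);H)\cap L^{2p}_{\rm loc}([0,\infty);V)$ such that $u(0)=u_0$ and, for every trigonometric polynomial $\phi\in\HH$,
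\begin{equation}\label{eq:weak}
\begin{split}
d\la u,\phi\ra={}&\Big[\sum_j\la F^j(u),\partial_j\phi\ra+\nu\la u,\Delta\phi\ra+\frac{\ve^2}2\int_\Theta\la\beta_\theta(L_\theta u),\Delta L_\theta\phi\ra\,d\pi\Big]dt\\
&+\ve\,(\sigma(u,\phi),dW)_\UU .
\end{split}
\end{equation}
\end{defn}

The definition contains no entropy or energy inequality and no moment bound. The filtration may be any one for which $W$ is a Wiener process.

\begin{thm}\label{thm:main}
Assume {\rm(A1)--(A4)}, as is the case in Propositions~\ref{prop:sys} and~\ref{prop:euler}. For all $\ve>0$, $\nu\ge0$ and $u_0\in H$, equation \eqref{eq:main} has a weak solution adapted to the filtration of $W$. Any two weak solutions with the same datum and the same $W$ are indistinguishable.
\end{thm}

This is the combination of Theorems~\ref{thm:unique} and~\ref{thm:exist} below. From now on (A1)--(A4) are in force.

\section{The uniqueness of weak solutions}\label{sec:unique}

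\begin{thm}\label{thm:unique}
Let $u,v$ be weak solutions with data $u_0,v_0\in H$, and let $\kappa=\ve^{-2}\|b\|_\UU^2$. Then, for all $T>0$,
\[
\E\|u(T)-v(T)\|_{-1}\le e^{\kappa T/2}\|u_0-v_0\|_{-1}.
\]
\end{thm}

The idea is as follows. After a change of probability only the noise and its correction remain. For the difference of two solutions in $H^{-1}$, the quadratic variation contributes at most the square in \eqref{eq:D}, and the correction contributes minus the product. We carry this out on finitely many Fourier modes and then pass to the limit.

\subsection*{The change of probability}
Fix $T>0$ and define $\Q$ by
\[
d\Q/d\PP=\exp\big(-\ve^{-1}(b,W(T))_\UU-\kappa T/2\big).
\]
By Girsanov's theorem, $Z(t)=W(t)+\ve^{-1}bt$ is a cylindrical Wiener process on $[0,T]$ under $\Q$. By (A4), equation \eqref{eq:weak} is equivalent to
\begin{equation}\label{eq:weakQ}
d\la u,\phi\ra=\Big[\nu\la u,\Delta\phi\ra+\frac{\ve^2}2\int_\Theta\la\beta_\theta(L_\theta u),\Delta L_\theta\phi\ra\,d\pi\Big]dt+\ve\,(\sigma(u,\phi),dZ)_\UU .
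\end{equation}
The Cauchy--Schwarz inequality gives, for every random variable $Y\ge0$,
\begin{equation}\label{eq:CS}
\E Y\le e^{\kappa T/2}(\EQ Y^2)^{1/2}.
\end{equation}

\subsection*{Two lemmata}

\begin{lem}\label{lem:ito}
Let $u,v$ satisfy \eqref{eq:weakQ}, with viscosities $\nu,\nu'$, for all $\phi\in\Pi_K\HH$. Let $G$ be a Fourier multiplier whose symbol is even, nonnegative and supported in $0<|k|_\infty\le K$. Put
\[
w=u-v,\qquad[g_\theta]=g_\theta(L_\theta u)-g_\theta(L_\theta v),\qquad[\beta_\theta]=\beta_\theta(L_\theta u)-\beta_\theta(L_\theta v).
\]
Then
\begin{equation}\label{eq:ito}
\begin{split}
d\la Gw,w\ra={}&\ve^2\int_\Theta\Big(\la\Lambda^2G[g_\theta],[g_\theta]\ra-\la\Lambda^2GL_\theta w,[\beta_\theta]\ra\Big)d\pi\,dt\\
&-2\la\Lambda^2Gw,\nu u-\nu'v\ra\,dt+2\ve\,(\sigma(u,Gw)-\sigma(v,Gw),dZ)_\UU .
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Choose an orthonormal basis $(\phi_i)$ of $\Pi_K\HH$ with $G\phi_i=G_i\phi_i$, and apply It\^o's formula to $\sum_iG_i\la w,\phi_i\ra^2$. The first order terms are twice the difference of the right-hand sides of \eqref{eq:weakQ}, evaluated at $\phi=Gw$. The second order term is
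\[
\ve^2\int_\Theta\sum_{i,j}G_i\la L_\theta^*\partial_j[g_\theta],\phi_i\ra^2d\pi=\ve^2\int_\Theta\sum_j\la GL_\theta^*\partial_j[g_\theta],L_\theta^*\partial_j[g_\theta]\ra\,d\pi .
\]
By \eqref{eq:coiso} it equals $\ve^2\int\la\Lambda^2G[g_\theta],[g_\theta]\ra\,d\pi$.
\end{proof}

Take $G=\Pi_K\Lambda^{-2}$. Then $\la\Lambda^2G[g_\theta],[g_\theta]\ra\le\|[g_\theta]\|_2^2$ and $\Lambda^2GL_\theta w=L_\theta w-L_\theta(w-\Pi_Kw)$. Using \eqref{eq:D}, (A1), (A2) and H\"older's inequality, we find
\begin{equation}\label{eq:key}
d\|\Pi_Kw\|_{-1}^2+\ve^2\DD(u,v)\,dt\le\big(\ve^2R_K-2\la\Pi_Kw,\nu u-\nu'v\ra\big)dt+d\mathcal N,
\end{equation}
where $\mathcal N$ is the stochastic integral in \eqref{eq:ito} and
\[
R_K=C(1+\|u\|_{2p}+\|v\|_{2p})^{2p-1}\|w-\Pi_Kw\|_{2p}.
\]

\begin{lem}\label{lem:contr}
Let $u,v$ be weak solutions with viscosities $\nu$ and $\nu'\in\{0,\nu\}$, and let $w=u-v$. For $0\le s\le t\le T$,
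\[
\EQ\Big[\|w(t)\|_{-1}^2+\ve^2\int_s^t\DD(u,v)\,dr\,\Big|\,\FF_s\Big]\le\|w(s)\|_{-1}^2+\frac{\nu-\nu'}2\,\EQ\Big[\int_s^t\|v\|_2^2\,dr\,\Big|\,\FF_s\Big].
\]
\end{lem}

\begin{proof}
Let $\tau_R$ be the smaller of $t$ and the first time at which $\int_s^\cdot(\|u\|_{2p}^{2p}+\|v\|_{2p}^{2p})\,dr$ reaches $R$. Fix an event in $\FF_s$ on which $\|w(s)\|_{-1}$ is bounded. On this event, \eqref{eq:key} shows that $\mathcal N-\mathcal N(s)$ is bounded below on $[s,\tau_R]$. Its expectation at $\tau_R$ over the event is therefore nonpositive.

Let $K\to\infty$. The contribution of $R_K$ vanishes by dominated convergence. The viscous term becomes $-2\la w,\nu u-\nu'v\ra$, which is at most $\frac12(\nu-\nu')\|v\|_2^2$ for both values of $\nu'$. Finally let $R\to\infty$ and use Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Apply Lemma~\ref{lem:contr} with $\nu'=\nu$, $s=0$ and $t=T$, and then \eqref{eq:CS}.
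\end{proof}

Since $v=0$ is a weak solution, Lemma~\ref{lem:contr} and (A3) also give
\begin{equation}\label{eq:apriori}
\EQ\Big[\int_s^T\big(\|u\|_4^4+\|u\|_{2p}^{2p}\big)dr\,\Big|\,\FF_s\Big]\le C\ve^{-2}\|u(s)\|_{-1}^2,
\end{equation}
with $C$ independent of $s$ and $T$.

\section{The existence of weak solutions}\label{sec:exist}

\begin{thm}\label{thm:exist}
For each $u_0\in H$ there is a weak solution adapted to the filtration of $W$. If $u_0\in\HH$, then for each $s\ge0$, almost surely,
\begin{equation}\label{eq:energy}
\|u(t)\|_2^2+2\nu\int_s^t\|\nabla u\|_2^2\,dr\le\|u(s)\|_2^2\quad\text{for all }t\ge s .
\end{equation}
\end{thm}

The proof has two steps. The solution is obtained under $\Q$ from the theory of monotone operators. The energy inequality is then inherited from the Galerkin approximations of \eqref{eq:weakQ}, for which it holds path by path.

\subsection*{The construction}
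We use Theorem~\ref{thm:KR} on the triple $V\subset H\subset V^*$, with $\alpha=2p$ and
\begin{gather*}
\la\mathcal Au,v\ra_{V^*,V}=-\frac{\ve^2}2\int_\Theta\la\beta_\theta(L_\theta u),L_\theta v\ra\,d\pi-\nu\la u,v\ra,\\
\mathcal B(u)h=-\ve\int_\Theta L_\theta^*\,h(\theta)\cdot\nabla g_\theta(L_\theta u)\,d\pi .
\end{gather*}
By \eqref{eq:coiso}, the squared Hilbert--Schmidt norm of $\mathcal B(u)-\mathcal B(v):\UU\to H$ is
\[
\ve^2\int_\Theta\|\Lambda^{-1}\nabla[g_\theta]\|_2^2\,d\pi\le\ve^2\int_\Theta\|[g_\theta]\|_2^2\,d\pi .
\]
By (A1) and (A2), both operators are continuous, and $\|\mathcal Au\|_{V^*}\le C(1+\|u\|_{2p}^{2p-1})$. Moreover,
\[
2\la\mathcal Au-\mathcal Av,u-v\ra_{V^*,V}+\|\mathcal B(u)-\mathcal B(v)\|_{HS}^2\le-\ve^2\DD(u,v)\le-c\ve^2\|u-v\|_{2p}^{2p}.
\]
This is the required monotonicity. Since $\mathcal A$ and $\mathcal B$ vanish at $0$, it is also the required coercivity.

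We obtain a solution of $du=\mathcal Au\,dt+\mathcal B(u)\,dZ$ on $[0,T]$, adapted to the filtration of $Z$, which is that of $W$. Pairing it in $H$ with $\Lambda^2\phi$ gives \eqref{eq:weakQ}, and hence \eqref{eq:weak}. By uniqueness, the solutions for different $T$ fit together.

\subsection*{The energy inequality}
Let $u_0\in\HH$, and first take $s=0$. Let $u^K$ be the $\Pi_K\HH$-valued solution of \eqref{eq:weakQ} with test functions in $\Pi_K\HH$ and $u^K(s)=\Pi_Ku(s)$. This is a finite dimensional equation with locally Lipschitz coefficients. With $\vt=L_\theta u^K$ we have
\[
\la g_\theta(\vt),\nabla\vt\ra=0,\qquad\la\Lambda^2\vt,\beta_\theta(\vt)\ra=\|\nabla g_\theta(\vt)\|_2^2 .
\]
So Lemma~\ref{lem:ito}, with $v=0$ and $G$ the projection onto $0<|k|_\infty\le K$, gives
\[
d\|u^K\|_2^2+2\nu\|\nabla u^K\|_2^2\,dt=-\ve^2\int_\Theta\|(I-\Pi_K)\nabla g_\theta(L_\theta u^K)\|_2^2\,d\pi\,dt\le0 .
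\]
Thus $u^K$ is global and bounded, and it satisfies \eqref{eq:energy}.

Now apply \eqref{eq:key} to the pair $(u^K,u)$. Here $\Pi_Kw(s)=0$ and $w-\Pi_Kw=\Pi_Ku-u$. Taking expectations and using (A3),
\[
\EQ\int_s^T\|u^K-u\|_{2p}^{2p}\,dt\le C\,\EQ\int_s^T\big(1+\|u\|_{2p}+\|u^K-u\|_{2p}\big)^{2p-1}\|u-\Pi_Ku\|_{2p}\,dt .
\]
By Young's inequality and \eqref{eq:apriori}, the left-hand side tends to zero. Along a subsequence, almost surely, $u^K\to u$ in $L^2((s,T)\times\T^N)$, and $u^K(t)\to u(t)$ in $L^2$ for almost every $t$. Lower semicontinuity gives \eqref{eq:energy} for almost every $t$, and continuity in $H$ then gives it for every $t$.

In particular $\|u(s)\|_2\le\|u_0\|_2$ for all $s$, so the same argument can be started at any $s>0$. This proves Theorem~\ref{thm:exist}.\qed

\section{Regularity, conservation and loss of energy}\label{sec:energy}

\begin{thm}\label{thm:energy}
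Let $u$ be the weak solution with datum $u_0\in\HH$.

\noindent{\rm(i)} For all $h\in\R^N$,
\[
\EQ\int_0^T\|u(\cdot+h)-u\|_4^4\,dt\le C\ve^{-2}|h|^2\|u_0\|_2^2 .
\]
Hence, almost surely, $u\in L^4(0,T;W^{\lambda,4})$ for all $\lambda<1/2$.

\noindent{\rm(ii)} Assume that the $g_\theta$ range over a finite set of polynomials, and that $u_0\in H^\gamma$ for an integer $\gamma>N/2+1$. Almost surely, $u\in L^\infty(0,t;H^\gamma)$ for some $t>0$, and for every such $t$ equality holds in \eqref{eq:energy} with $s=0$.

\noindent{\rm(iii)} Almost surely, $\|u(t)\|_2\to0$ as $t\to\infty$.
\end{thm}

In the setting of (ii) with $\nu=0$, every nonzero solution therefore conserves its energy at first and almost surely becomes singular in finite time.

\begin{proof}
(i) For $\rho>0$, the operator $G_\rho=(1-\rho^2\Delta)^{-1}$ is the convolution with $\Gamma_\rho=\rho^{-N}\Gamma(\cdot/\rho)$. Here $\Gamma$ is an even probability density on $\R^N$ that is bounded below on $\{|y|\le2\}$. We have $\Lambda^2G_\rho=\rho^{-2}(I-G_\rho)$ and
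\[
\la(I-G_\rho)f_1,f_2\ra=\frac12\int\Gamma_\rho(y)\,\la f_1(\cdot+y)-f_1,\,f_2(\cdot+y)-f_2\ra\,dy .
\]
Use Lemma~\ref{lem:ito} with $v=0$ and with $G$ the restriction of $G_\rho$ to $0<|k|_\infty\le K$. Take expectations and let $K\to\infty$, which \eqref{eq:apriori} permits. Since $L_\theta$ commutes with translations, we get
\[
\frac{\ve^2}{2\rho^2}\,\EQ\int_0^T\!\!\int\Gamma_\rho(y)\,\DD(u(\cdot+y),u)\,dy\,dt\le\|u_0\|_2^2 .
\]
By (A3), the claim holds on average over $|y|\le2\rho$, with $\rho^2$ in place of $|h|^2$. Take $\rho=|h|$, write $h=y+(h-y)$, and average the triangle inequality over $|y|\le\rho$. This proves the estimate. Integrating it against $|h|^{-N-4\lambda}dh$ over $|h|\le1$ gives the Sobolev regularity.

(ii) Let $\vt$ be smooth, $a=g_\theta'(\vt)$ and $|\alpha|\le\gamma$. Put
\[
S_1=[\partial^\alpha,a]\,\partial_j\vt,\qquad S_2=[[\partial^\alpha,a],a]\,\partial_j\vt .
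\]
Expanding the commutators gives
\begin{gather*}
\|\partial^\alpha\partial_jg_\theta(\vt)\|_2^2-\la\partial^\alpha\partial_j\vt,\partial^\alpha\partial_j\beta_\theta(\vt)\ra=\|S_1\|_2^2+\la\partial^\alpha\vt,\partial_jS_2\ra,\\
\la\partial^\alpha\vt,\partial^\alpha\partial_jg_\theta(\vt)\ra=-\tfrac12\la\partial_ja,(\partial^\alpha\vt)^2\ra+\la\partial^\alpha\vt,S_1\ra .
\end{gather*}
Both $S_1$ and $\partial_jS_2$ are sums of products of derivatives of $\nabla a$ and $\nabla\vt$, of total order at most $\gamma-1$. Since $\gamma-1>N/2$, Moser's product inequality bounds both right-hand sides in terms of $\|\vt\|_{H^\gamma}$.

Let $u^K$ be the Galerkin approximation started at time $0$, and let $Y^K=\sum_{|\alpha|\le\gamma}\|\partial^\alpha u^K\|_2^2$. Let $Y_0$ be the same quantity for $u_0$. As long as $Y^K\le Y_0+1$, Lemma~\ref{lem:ito} and the above identities show that the drift of $Y^K$ is bounded above and its diffusion coefficient is bounded, uniformly in $K$. By Doob's inequality, for small $t$,
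\[
\Q\big(\sup\nolimits_{[0,t]}Y^K>Y_0+1\big)\le Ct .
\]
The convergence $u^K\to u$ and Fatou's lemma give the same bound for $u$. This proves the first claim.

For the second, stop $u$ at the first time after which $\int_0^\cdot\|u\|_{H^\gamma}^{2p}\,dr$ exceeds $R$. Apply Lemma~\ref{lem:ito} to $u$ and $v=0$, with $G$ the projection onto $0<|k|_\infty\le K$. With $\vt=L_\theta u$, the integrands
\[
\|\Pi_K\nabla g_\theta(\vt)\|_2^2-\la\Pi_K\nabla\vt,\nabla\beta_\theta(\vt)\ra\qquad\text{and}\qquad|\la g_\theta(\vt),\nabla\Pi_K\vt\ra|^2
\]
tend to zero as $K\to\infty$. They are bounded by $C(1+\|u\|_{H^\gamma})^{2p}$, where for the second we integrate by parts and use $\|u\|_2\le\|u_0\|_2$. So the drift due to the noise and the stochastic integral both vanish in the limit. As $R$ is arbitrary, the equality follows.

(iii) Let $\eta>0$. By \eqref{eq:energy} and \eqref{eq:apriori}, for all $s\ge0$ and $S>0$, with $T=s+S$,
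\[
\EQ\big[\|u(s+S)\|_2^4\,|\,\FF_s\big]\le C\ve^{-2}S^{-1}\|u_0\|_2^2 .
\]
Choose $S$, independently of $s$, so that $\{\|u(s+S)\|_2\le\eta\}$ has conditional $\Q$-probability at least $1/2$. By the Cauchy--Schwarz inequality, its conditional $\PP$-probability is at least $\frac14e^{-\kappa S}$. Taking $s=0,S,2S,\dots$, we see that almost surely $\|u(lS)\|_2\le\eta$ for some $l$. By \eqref{eq:energy} this bound persists at all later times.
\end{proof}

\section{The limits of vanishing viscosity and vanishing noise}\label{sec:limits}

\begin{thm}\label{thm:limits}
Let $u_0\in\HH$ and $T>0$.

\noindent{\rm(i)} Fix $\ve>0$ and let $u^\nu$ be the solution with viscosity $\nu$. Then
\[
\E\|u^\nu(T)-u^0(T)\|_{-1}\le e^{\kappa T/2}\sqrt{\nu T}\,\|u_0\|_2,
\]
and $u^\nu\to u^0$ in $L^4((0,T)\times\T^N)$ in probability as $\nu\to0$.

\noindent{\rm(ii)} Fix $\nu\ge0$. Let $p=2$ and let the $\Phi^j$ be polynomials of degree at most $3$. If \eqref{eq:main} with $\ve=0$ has a smooth solution $v$ on $[0,T]$ with datum $u_0$, then the solution $u$ with intensity $\ve$ satisfies
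\[
\E\sup_{[0,T]}\|u-v\|_2^2\to0\quad\text{as }\ve\to0 .
\]
\end{thm}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:contr} with $\nu'=0$, together with (A3), \eqref{eq:energy} and \eqref{eq:CS}.

For (ii) we work under $\PP$, with $\ve\le1$ and constants independent of $\ve$. We first bound $u$ in $L^4$. Choose $q\in(2,4)$ such that $H^1\subset L^q$. In \eqref{eq:key} for the pair $(u,0)$, replace $dZ$ by $dW+\ve^{-1}b\,dt$. By (A4), interpolation and $\|u\|_2\le\|u_0\|_2$, the new drift satisfies
\[
2\sum_j\la F^j(u),\partial_j\Pi_K\Lambda^{-2}u\ra\le C\big(1+\|u\|_{2q/(q-1)}^2\big)\|u\|_2\le C\big(1+\|u\|_4^{4/q}\big).
\]
Arguing as in Lemma~\ref{lem:contr}, we find that $Y=\E\int_0^{\tau_R}\|u\|_4^4\,dt$ satisfies $\ve^2Y\le C(1+Y^{1/q})$. Letting $R\to\infty$ gives
\begin{equation}\label{eq:L4}
\E\int_0^T\|u\|_4^4\,dt\le C\ve^{-2q/(q-1)} .
\end{equation}

Next we use the relative entropy method \cite{D16}. The functions $\nabla L_\theta v$ and $\Delta L_\theta v$ are bounded uniformly in $\theta$, and \eqref{eq:weak} extends to the test function $v$. Let $\mathcal R(t)$ be the sum of the two terms containing $\ve$ in the resulting formula for $\la u(t),v(t)\ra$. The symmetry of $DF^j$, \eqref{eq:energy} and the energy equality for $v$ give
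\[
\tfrac12\|u(t)-v(t)\|_2^2\le-\int_0^t\sum_j\la F^j(u)-F^j(v)-DF^j(v)(u-v),\partial_jv\ra\,dr-\mathcal R(t).
\]
The integrand is at most $C\|u-v\|_2^2$ in absolute value. By Gronwall's lemma, $\sup\|u-v\|_2^2\le C\sup|\mathcal R|$.

Finally, $\|\sigma(u,v)\|_\UU\le C$, and by (A2)
\[
\int_\Theta\|L_\theta u\|_3^3\,d\pi\le\|u\|_2\int_\Theta\|L_\theta u\|_4^2\,d\pi\le C\|u\|_4^2 .
\]
Doob's inequality and \eqref{eq:L4} now yield $\E\sup|\mathcal R|\le C\ve+C\ve^{(q-2)/(q-1)}$.
\end{proof}

\section{The relation with pathwise entropy solutions}\label{sec:pathwise}

In this section $\nu=0$, $u_0\in\HH$ is bounded, and the noise is that of Proposition~\ref{prop:sys}(i). We label $\Theta$ by $m=1,\dots,M$ and write $g_m(r)=r^{q_m}/q_m$. With $z^m(t)=b(m)t+\ve W^m(t)=\ve Z^m(t)$, the equation reads
\begin{equation}\label{eq:rough}
du+\sum_me_m\nabla g_m(e_m\cdot u)\circ dz^m=0 .
\end{equation}
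Each term alone is a scalar conservation law with a rough flux. We show that Definition~\ref{def:weak} agrees with the solution that these scalar laws generate, a construction in which no It\^o correction is inserted.

\subsection*{Scalar laws}

\begin{prop}\label{prop:scalar}
For any finite family of polynomials $g_m$ vanishing at $0$, the pathwise entropy solution of $d\vt+\sum_m\nabla g_m(\vt)\circ dz^m=0$ with bounded datum satisfies
\[
d\la\vt,\phi\ra=\frac{\ve^2}2\sum_m\la\beta_m(\vt),\Delta\phi\ra\,dt+\ve\sum_m\la g_m(\vt),\nabla\phi\ra\cdot dZ^m
\]
for all smooth $\phi$. Consequently, if $n=1$, every weak solution of \eqref{eq:rough} is the pathwise entropy solution. As $\ve\to0$, it converges almost surely in $C([0,T];L^1)$ to Kru\v zkov's solution of $\partial_tu+\sum_j\partial_jF^j(u)=0$.
\end{prop}

\begin{proof}
Write $z_{s,t}=z(t)-z(s)$, and let $\chi$ be the kinetic function of $\vt$. For smooth $z$, test the kinetic equation \eqref{eq:kinetic} on $[s,t]$ with $\phi\big(x+\sum_mg_m'(\xi)z^m_{r,t}\big)$, which is constant along its characteristics. This gives
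\begin{multline*}
\Big|\la\vt(t),\phi\ra-\iint\chi(x,\xi,s)\,\phi\Big(x+\sum_mg_m'(\xi)z^m_{s,t}\Big)dx\,d\xi\Big|\\
\le C\sup_{r\in[s,t]}|z_{r,t}|\,\big(\|\vt(s)\|_2^2-\|\vt(t)\|_2^2\big).
\end{multline*}
The inequality passes to the limit for continuous $z$. Summed over a partition, its right-hand side tends to zero with the mesh.

Expand $\phi$ to second order on the left-hand side. The coefficients are continuous and adapted. So the first order terms converge in probability to the It\^o integral, the second order terms converge to the integral against the quadratic variation, and the remainder vanishes. This proves the identity.

The second claim follows from Theorem~\ref{thm:unique}, and the third from the continuity of the pathwise entropy solution with respect to $z$.
\end{proof}

\subsection*{Systems}
For bounded $U$, let $S_m(s,t)U$ be obtained by evolving $e_m\cdot U$ from time $s$ to time $t$ as the pathwise entropy solution of $d\vt+\nabla g_m(\vt)\circ dz^m=0$, while the part of $U$ orthogonal to $e_m$ is left unchanged. Given $J\ge1$, put $t_l=lT/J$, $U_0=u_0$ and
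\[
U_{l+1}=S_M(t_l,t_{l+1})\cdots S_1(t_l,t_{l+1})\,U_l .
\]

\begin{thm}\label{thm:split}
As $J\to\infty$, $U_J\to u(T)$ in $H$ in probability.
\end{thm}

\begin{proof}
We work under $\Q$. For $t\in[t_l,t_{l+1}]$ let
\[
U_{l,m}(t)=S_m(t_l,t)S_{m-1}(t_l,t_{l+1})\cdots S_1(t_l,t_{l+1})U_l,\qquad\vt_m(t)=e_m\cdot U_{l,m}(t).
\]
For fixed $J$ these functions are bounded, and $\|U_{l,m}(t)\|_2\le\|u_0\|_2$. By Proposition~\ref{prop:scalar}, $U_{l,m}$ satisfies \eqref{eq:weakQ} with the $m$-th noise alone. The filtration is generated by $\FF_{t_l}$, the increments of $Z^1,\dots,Z^{m-1}$ on $[t_l,t_{l+1}]$, and those of $Z^m$ on $[t_l,t]$.

Put
\[
X_m=(\vt_m,g_m(\vt_m),\beta_m(\vt_m)),\qquad Y_m=(e_m\cdot u,g_m(e_m\cdot u),\beta_m(e_m\cdot u)).
\]
We regard them as elements of $L^{2q_m}\times L^2\times L^{2q_m/(2q_m-1)}$ over $\Omega\times(0,T)\times\T^N$. On this space the symmetric bilinear form
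\[
\mathfrak b(X,Y)=\ve^2\,\EQ\int_0^T\Big((\nabla X^2,\nabla Y^2)_{-1}-\tfrac12\la X^1,Y^3\ra-\tfrac12\la X^3,Y^1\ra\Big)dt
\]
is continuous. By \eqref{eq:D}, $\mathfrak b(X_m-Y_m,X_m-Y_m)\le0$. Lemma~\ref{lem:ito} with $v=0$, $G=\Pi_K\Lambda^{-2}$ and $K\to\infty$ gives
\begin{align*}
\EQ\|U_J\|_{-1}^2&=\|u_0\|_{-1}^2+\sum_m\mathfrak b(X_m,X_m),\\
\EQ\|u(T)\|_{-1}^2&=\|u_0\|_{-1}^2+\sum_m\mathfrak b(Y_m,Y_m).
\end{align*}
The first identity and \eqref{eq:monomial} bound $X_m$ uniformly in $J$ when $q_m\ge2$. When $q_m=1$, the $L^2$-bound does so.

We claim that, for fixed $K$ and as $J\to\infty$,
\begin{equation}\label{eq:cross}
\EQ(U_J,\Pi_Ku(T))_{-1}=\|\Pi_Ku_0\|_{-1}^2+\sum_m\mathfrak b(X_m,\Pi_KY_m)+o(1).
\end{equation}
Removing $\Pi_K$ from \eqref{eq:cross} causes an error that tends to zero as $K\to\infty$, uniformly in $J$. So the claim implies
\[
\EQ\|U_J-u(T)\|_{-1}^2=\sum_m\mathfrak b(X_m-Y_m,X_m-Y_m)+o(1)\le o(1),
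\]
which proves the theorem.

To prove \eqref{eq:cross}, let $y=\Pi_Ku$ and write
\[
\Pi_K(U_{l+1}-U_l)=\alpha_l+\mu_l,\qquad y(t_{l+1})-y(t_l)=\alpha_l'+\mu_l',
\]
where $\alpha_l,\alpha'_l$ are the time integrals and $\mu_l,\mu'_l$ the stochastic integrals. The increment of $\EQ(U_l,y(t_l))_{-1}$ is the expectation of
\[
(\alpha_l,y(t_l))_{-1}+(U_{l+1},\alpha_l')_{-1}+(\alpha_l,\mu_l')_{-1}+(\mu_l,\mu_l')_{-1}.
\]
We sum each of these four terms over $l$.

In the first, $y(t_l)$ may be replaced by $y(t)$ inside the time integral, because $y$ is continuous and bounded. In the second, $U_{l+1}$ may be replaced by $U_{l,m}(t)$. Indeed, $\Pi_K(U_{l+1}-U_{l,m}(t))$ is bounded, and its norm in $L^1(\Omega\times(0,T))$ is $O(J^{-1/2})$ by the bound on the $X_m$. These two terms give the last two parts of $\sum_m\mathfrak b(X_m,\Pi_KY_m)$.

For the third term, note that the right-hand side of \eqref{eq:apriori} is at most a constant $C_0$. Iterating \eqref{eq:apriori} gives $\EQ\big(\int_0^T\|u\|_{2p}^{2p}dt\big)^i\le i!\,C_0^i$ for all $i$. The martingale part of $y$ is thus continuous with moments of all orders, and $\max_l\|\mu_l'\|_{-1}\to0$ in $L^{2p}(\Omega)$. Since $\sum_l\|\alpha_l\|_{-1}$ is bounded in $L^{2p/(2p-1)}(\Omega)$, the third term vanishes in the limit.

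In the fourth term, replace the integrand $Y^2_{m'}$ of $\mu_l'$ by its average over $[t_{l-1},t_l]$, and by $0$ if $l=0$. These averages converge in $L^2$, so the total error is $o(1)$ by the Cauchy--Schwarz inequality. Now $\mu_l'$ is a combination of the increments of the $Z^{m'}$ with $\FF_{t_l}$-measurable coefficients. Consider the product of such a summand with the $m$-th stochastic integral in $\mu_l$. If $m'>m$, its mean is zero by independence. If $m'<m$, its mean is zero because the summand is measurable at the initial time of the $m$-th filtration. If $m'=m$, It\^o's isometry gives the first part of $\mathfrak b(X_m,\Pi_KY_m)$, up to $o(1)$. This proves \eqref{eq:cross}.
\end{proof}

\appendix

\section{Results on monotone equations and pathwise entropy solutions}

\subsection*{Monotone stochastic evolution equations}
The following is a special case of the theorem of Krylov and Rozovskii \cite{KR81}; see \cite[Theorem 4.2.4]{LR15}.

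\begin{thm}\label{thm:KR}
Let $V$ be a separable reflexive Banach space, continuously and densely embedded in a separable Hilbert space $H$. Let $Z$ be a cylindrical Wiener process on a separable Hilbert space $\UU$. Let $\mathcal A:V\to V^*$ be continuous, and let $\mathcal B$ be a continuous map from $V$ to the Hilbert--Schmidt operators from $\UU$ to $H$. Assume that, for some $\alpha>1$ and $c,C>0$ and all $u,v\in V$,
\begin{gather*}
2\la\mathcal Au-\mathcal Av,u-v\ra_{V^*,V}+\|\mathcal B(u)-\mathcal B(v)\|_{HS}^2\le0,\\
2\la\mathcal Au,u\ra_{V^*,V}+\|\mathcal B(u)\|_{HS}^2\le C-c\|u\|_V^\alpha,\qquad\|\mathcal Au\|_{V^*}\le C(1+\|u\|_V^{\alpha-1}).
\end{gather*}
Then, for each $u_0\in H$, there is a continuous adapted $H$-valued process $u\in L^\alpha(\Omega\times(0,T);V)$ such that $du=\mathcal Au\,dt+\mathcal B(u)\,dZ$ in $V^*$ and $u(0)=u_0$.
\end{thm}

\subsection*{Pathwise entropy solutions}
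Consider $d\vt+\sum_m\nabla g_m(\vt)\circ dz^m=0$ with smooth $g_m$ and $\vt_0\in L^\infty(\T^N)$. For smooth $z$, the entropy solution obeys the maximum principle and conserves its mean. Its kinetic function $\chi=1_{0<\xi<\vt}-1_{\vt<\xi<0}$ solves
\begin{equation}\label{eq:kinetic}
\partial_t\chi+\sum_mg_m'(\xi)\,\dot z^m\cdot\nabla_x\chi=\partial_\xi\mathfrak m .
\end{equation}
Here $\mathfrak m$ is a nonnegative measure, supported in $|\xi|\le\|\vt_0\|_\infty$, whose mass over $[s,t]$ is $\frac12(\|\vt(s)\|_2^2-\|\vt(t)\|_2^2)$.

The map $z\mapsto\vt$ extends continuously from $C([0,T])$ to $C([0,T];L^1)$, and the extension is the pathwise entropy solution. This is due to \cite{LPS13}; see \cite{GS17} for the periodic setting and \cite{GS15} for matrix valued fluxes. The diagonal periodic theory already contains the case used here, as one sees by considering $\vt(x_1+\dots+x_M)$ on $\T^{NM}$.

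\end{document}
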